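# The dynamic Signorini problem of linear elasticity: existence for all finite-energy data, and non-uniqueness of energy-conserving solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a linearly elastic body in frictionless contact with a rigid obstacle, without viscosity, admits a motion for every admissible finite-energy initial state. The material is assumed smooth and isotropic only near the contact surface. The solutions are strongly continuous in the energy space, and their energy excess is as small as we wish. For a dense set of initial states there are uncountably many solutions that conserve energy exactly. The proof combines the time-smoothing principle of Blazek, Stolk and Symes with a convex integration scheme based on surface waves faster than the Rayleigh speed.

## 1. The problem and the results

We make the following assumptions.

- $\Omega\subset\mathbb R^d$, $d\ge2$, is a bounded Lipschitz domain with **inward** unit normal $\nu$. The clamped part $\Gamma_D\subset\partial\Omega$ is measurable and may be empty.
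- The contact surface $\Gamma\subset\partial\Omega\setminus\Gamma_D$ is nonempty and relatively open, and $\partial\Omega$ is $C^\infty$ near each of its points. A union of open faces of a polyhedron is allowed.
- The density $\rho$ and the elasticity tensor $\mathbb C$ are bounded, measurable and uniformly positive, and $\mathbb C$ has the usual symmetries. In a neighbourhood of $\Gamma$ in $\overline\Omega$ they are smooth, and $\mathbb C$ is isotropic with Lamé moduli $\lambda,\mu$.

Write $\mathsf S(u)=\mathbb C\nabla^{\rm sym}u$. The dynamic Signorini problem with gap $g$ is

$$
\begin{gathered}
\rho\ddot u-\operatorname{div}\mathsf S(u)=\rho f\quad\text{in }\Omega,\\
-\mathsf S(u)\nu=p\nu,\quad p\ge0,\quad g+u\cdot\nu\ge0,\quad p\,(g+u\cdot\nu)=0\quad\text{on }\Gamma,
\end{gathered}
$$

with $u=0$ on $\Gamma_D$ and zero traction elsewhere.

Let $H=L^2(\Omega;\mathbb R^d)$ with $(u,v)=\int\rho\,u\cdot v$, and let $V=\{v\in H^1(\Omega;\mathbb R^d):v|_{\Gamma_D}=0\}$. Put

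$$\langle Au,v\rangle=a(u,v)=\int_\Omega\mathsf S(u):\nabla v,\qquad \|v\|^2=a(v,v)+\|v\|_H^2 .$$

By Korn's inequality, $\|\cdot\|$ is equivalent to the $H^1$ norm. The dual norm is $\|\cdot\|_*$. Let $\gamma v=v\cdot\nu|_\Gamma$. We assume $g=\gamma G$ for some $G\in V$, and set $K=\{v\in V:\gamma(v+G)\ge0\}$.

The *state* of $u$ at time $t$ is $(u(t),\dot u(t))\in V\times H$. The space

$$X=C([0,T];V)\cap C^1([0,T];H)$$

is normed by the supremum of the Hilbert norm of the state. We use the same letter on subintervals.

**Definition.** A *solution* is a function $u\in X$ with values in $K$ such that $p_u:=\ddot u+Au-f$ belongs to $L^\infty_{\rm loc}((0,T];V^*)$ and, for almost every $t$,

$$\langle p_u(t),v-u(t)\rangle\ge0\qquad\text{for all }v\in K.\tag{1}$$

Integrating (1) by parts on $(\sigma,T)$ and letting $\sigma\to0$ gives the customary weaker formulation: for all $K$-valued $v\in L^2(0,T;V)\cap H^1(0,T;H)$,

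$$\int_0^T\big[a(u,v-u)-(\dot u,\dot v-\dot u)-(f,v-u)\big]dt+\big[(\dot u,v-u)\big]_0^T\ge0 .$$

The energy and the energy excess are

$$E(u;t)=\tfrac12\|\dot u(t)\|_H^2+\tfrac12a(u(t),u(t)),\qquad B_u(t)=E(u;t)-E(u;0)-\int_0^t(f,\dot u).$$

### Previous results

For the *scalar* wave equation, Lebeau and Schatzman [LS] proved existence, uniqueness and energy conservation in a half-space. Kim [K] proved existence in general domains.

For the elastic system, existence is known after changing the model. One can add viscosity (see [EJK]), or impose the constraint on $u+\delta\dot u$ with $\delta>0$ (Itou and Kashiwabara [IK]).

For the unmodified system, a 2006 note of Cao and Quintela [CQ] states an existence result obtained by time discretisation. I have not examined its proof and do not use it. The later literature treats the problem as open [IK, BI, ADG]. For example, Ballard and Iurlano [BI] write that "no existence of solution has been proved yet for elastodynamics with frictionless unilateral contact condition on the boundary". Uniqueness is also listed as unsolved in [IK].

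### New results

**Theorem 1.** Let $u_0\in K$, $u_1\in H$ and $f\in L^1(0,T;H)$. Let $0<\tau<T$, and let $\varepsilon:[0,T]\to(0,\infty)$ be continuous. There are uncountably many solutions with initial state $(u_0,u_1)$, all equal on $[0,\tau]$, such that

$$B_u\le\varepsilon\ \text{ on }[0,T],\qquad B_u=\varepsilon\ \text{ on }[\tau,T].$$

**Corollary 2.** Let $f=0$. The initial states admitting uncountably many solutions with exactly constant energy on $[0,T]$ are dense in $K\times H$.

Thus existence holds for all data, and uniqueness fails even among energy-conserving solutions. I do not prove that *every* initial state admits a solution with $B_u\le0$.

### Method

Blazek, Stolk and Symes [BSS, Proposition 1 and Theorem 6] showed that smoothing a weak solution **in time alone** makes it a strong solution. They also showed that time regularity of the source controls traces. Neither fact needs spatial regularity of the coefficients.

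This principle suits the contact problem because convolution with a nonnegative kernel preserves both Signorini inequalities. It loses only the condition $p(g+u\cdot\nu)=0$. We use the principle in Lemmas 5 and 7, and restore the lost condition by convex integration, following the subsolution strategy of De Lellis and Székelyhidi [DS].

The restoring mechanism is a classical fact about moving loads (see [GB]). A pressure travelling between the Rayleigh and shear speeds displaces the surface *against* the load. We concentrate such pressures at exponentially small scales, as in the capacity scaling of Cioranescu and Murat [CM].

## 2. Preliminaries

Rescale time so that $T=1$. Constants $C$ depend only on the domain and the material. Terms $O(\cdot)$ and $o(1)$ may depend on all objects already fixed, and are uniform in $t$. Statements about pressures hold for almost every $t$.

Let

$$\mathcal C=\{v\in V:\gamma v\ge0\},\qquad \mathcal C^*=\{p\in V^*:\langle p,v\rangle\ge0\text{ for all }v\in\mathcal C\}.$$

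Write $v\succeq w$ if $v-w\in\mathcal C$. Since $K=\mathcal C-G$, condition (1) says that $p_u\in\mathcal C^*$ and that the *defect*

$$j_u(t)=\langle p_u(t),u(t)+G\rangle$$

vanishes.

A *subsolution* is a function $u\in X$ with initial state $(u_0,u_1)$ such that

$$u+G\succeq0,\qquad p_u\in L^\infty_{\rm loc}((0,1];V^*),\qquad p_u\in\mathcal C^*,\qquad \operatorname*{ess\,lim}_{t\to0}j_u(t)=0 .$$

Subsolutions on $[0,t_0]$ are defined in the same way. Their defects are nonnegative. Put

$$J(u)=\operatorname{ess\,sup}j_u,\qquad \Pi(u,t)=\operatorname*{ess\,sup}_{(t,1)}\|p_u\|_* .$$

For $0<s\le1$ let $\|v\|_s^2=a(v,v)+s^{-2}\|v\|_H^2$, with dual norm $\|\cdot\|_{s,*}$. We use four elementary facts.

**(P1)** Identify a function $P$ on $\Gamma$ with the functional $v\mapsto\int_\Gamma P\,\gamma v$. By the bipolar theorem, the nonnegative functions in $C_c^\infty(\Gamma)$ are dense in $\mathcal C^*$.

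**(P2)** There is a smooth field $\mathbf n$ on $\overline\Omega$ with $\mathbf n\cdot\nu\ge1$ almost everywhere on $\partial\Omega$ [G, Lemma 1.5.1.9]. For $v\in V$, the field $v^\sharp=|v|\mathbf n\in V$ satisfies

$$v^\sharp\succeq\pm v,\qquad \|v^\sharp\|_s\le C\|v\|_s .$$

If $w\in W^{1,1}(t_0,1;V)$, then $z=w(t_0)^\sharp+\int_{t_0}^1\dot w^\sharp$ satisfies $z\succeq\pm w(t)$ for all $t$, and $\|z\|\le C(\|w(t_0)\|+\int\|\dot w\|)$. We call $z$ a *majorant* of $w$.

**(P3)** If $E(u;t)\le c+\int_{t_0}^t(f,\dot u)$ for all $t\ge t_0$, then $\sup E\le2c+C\|f\|^2_{L^1H}$. The map $u\mapsto B_u\in C[0,1]$ is Lipschitz on bounded subsets of $X$.

**(P4)** Let $0\le s_k\le t_k\to0$. Suppose $u^k\in X$ on $[s_k,t_k]$ starts from $(u_0,u_1)$, has $p_{u^k}\in\mathcal C^*$, and has energy excess at most $o(1)$, measured from $s_k$. Then its state at $t_k$ tends to $(u_0,u_1)$.

Indeed, the states are bounded by (P3), so $u^k(t_k)\to u_0$ in $H$. Elements of $\mathcal C^*$ annihilate $C_c^\infty(\Omega;\mathbb R^d)$, so the equation gives $\dot u^k(t_k)\rightharpoonup u_1$. The states therefore converge weakly, and the energy bound makes the convergence strong.

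## 3. Controlling the gap with bounded pressures

Fix $s\in(0,1]$, $M,\delta>0$, $\psi\in\mathcal C$ and a *drift* $v_0\in V$. The drift is zero unless stated otherwise. Put

$$\mathcal P=\{p\in\mathcal C^*:\ \|p\|_{s,*}\le M,\ \langle p,\psi\rangle\le\delta\}.$$

**Lemma 3 (damped flow).** There is a causal evolution that assigns a function $u\in X$ on $[t_0,t_1]$ to each state at $t_0$ and each force $f\in L^1H$. For a fixed force, it increases distances between states by a factor at most $e^{t-t_0}$. Moreover:

(a) $p=\ddot u+Au-f\in\mathcal P$.

(b) The *dissipation* $D(t)=E(u;t_0)-E(u;t)+\int_{t_0}^t[(f,\dot u)+\langle p,v_0\rangle]$ is nondecreasing.

(c) There is $z\in\mathcal C$ with $\|z\|_s\le CD(t_1)/M$ such that, on $[t_0,t_1]$,

$$u(t)-u(t_0)-(t-t_0)v_0\succeq-z-\delta^{-1}D(t_1)\psi .$$

(d) Let $s=1$ and $v_0=0$. Let $w$ be a flow with the same force and parameters, except that $\psi$ is replaced by $0$. Then

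$$E(u-w;t)\le E(u-w;t_0)+R\,D(t),\qquad R=\max\{1,M\|\psi\|/\delta\}.$$

*Proof.* Define

$$\Psi(v)=\min\{M\|b\|_s+\delta\theta:\ b\in V,\ \theta\ge0,\ v+b+\theta\psi\succeq0\}.$$

The minimum exists by weak compactness. The function $\Psi$ is nonnegative, sublinear and continuous on $V$. Testing on $\mathcal C$, on $-b$ and on $-\psi$ shows that $\partial\Psi(0)=-\mathcal P$. Hence $-p\in\partial\Psi(v)$ exactly when $p\in\mathcal P$ and $-\langle p,v\rangle=\Psi(v)$.

We solve $\ddot u+Au+\partial\Psi(\dot u-v_0)\ni f$. On $V\times H$ define

$$\mathcal A(u,v)=\{-v\}\times\big((Au+\partial\Psi(v-v_0))\cap H\big),\qquad v\in V.$$

Then $\mathcal A+I$ is monotone. Also $\mathcal A+2I$ is onto, because eliminating $u$ leaves a coercive convex minimisation for $v$. So $\mathcal A+I$ is maximal monotone. Its domain is dense, since it contains $((A+I)^{-1}(h-\xi),v)$ for all $v\in V$, $\xi\in\partial\Psi(v-v_0)$ and $h\in H$.

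By [B, Theorem 3.17], data in the domain and forces of bounded variation give Lipschitz solutions in $V\times H$. General data give uniform limits of these, with the stated stability.

For Lipschitz solutions, (a) holds and $D'=\Psi(\dot u-v_0)$. By sublinearity,

$$\Psi\big(u(t')-u(t)-(t'-t)v_0\big)\le D(t')-D(t)\qquad(t<t').\tag{2}$$

Properties (a), (b) and (2) pass to limits.

For (c), apply (2) to the intervals of a partition. This gives pairs $(b_i,\theta_i)$ with $\sum(M\|b_i\|_s+\delta\theta_i)\le D(t_1)$. Then (c) holds at the nodes with $z=\sum b_i^\sharp$. Take a weak limit of these $z$ along nested partitions with mesh tending to zero, and use the continuity of $u$.

For (d), it suffices to treat Lipschitz solutions. Let $q$ be the pressure of $w$. We have $\langle p,\dot u\rangle\le0$. The pressure set of $w$ contains $\mathcal P$, so $\langle q-p,\dot w\rangle\le0$. Finally $q/R\in\mathcal P$, so $-\langle q,\dot u\rangle\le R\Psi(\dot u)$. Adding these gives

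$$\tfrac d{dt}E(u-w;t)=\langle p-q,\dot u-\dot w\rangle\le RD'.\qquad\blacksquare$$

Below, *dyadic* means of the form $2^{-k}$ with $k\ge0$.

**Lemma 4 (lifting the gap).** Let $\psi,z\in\mathcal C$ and let $s$ be dyadic. Write $[q]_t=\max\{\|q\|_{t,*},\langle q,\psi\rangle\}$. There is $\ell\in X$ with zero initial state such that $q=\ddot\ell+A\ell\in\mathcal C^*$ and

$$\|\ell(t)\|_t+\|\dot\ell(t)\|_H+[q(t)]_t\le\kappa(t),\qquad \ell(t)+\kappa(t)\psi\succeq\mathbf 1_{t\ge s}\,z,$$

where $\kappa(t)=C\|z\|_s\min\{1,t/s\}$.

*Proof.* Assume $\zeta=\|z\|_s>0$, and let $L$ be a large constant. Set $v=0$ on $[0,s/2]$. Continue $v$ on each dyadic interval $[r,2r]\subset[s/2,1]$ by the damped flow with zero force, norm parameter $2r$, the given $\psi$, and $M=\delta=L\zeta$. Use the drift $2z/s$ on the first interval and no drift afterwards.

Let $q$ be the pressure and $D$ the accumulated dissipation. With $t'=\min\{t,s\}$,

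$$E(v;t)+D(t)=\frac2s\int_{s/2}^{t'}\langle q,z\rangle=\frac2s(\dot v(t'),z)+\frac2s\int_{s/2}^{t'}a(v,z)\le C\zeta\sup E(v;\cdot)^{1/2}.$$

Thus $E+D\le C\zeta^2$, with $C$ independent of $L$. Apply Lemma 3(c) on each interval, and use $\|\cdot\|_r\le2\|\cdot\|_{2r}$. For $L$ large we obtain $z_r\in\mathcal C$ with

$$v(t)\succeq\mathbf 1_{t\ge s}z-\sum_{r\ge s/2}\mathbf 1_{t\ge r}z_r-\zeta\mathbf 1_{t\ge s/2}\psi,\qquad\sum_r\|z_r\|_r\le\zeta/4.\tag{3}$$

We have $\|v(t)\|_H\le t\sup\|\dot v\|_H$, and $\|q\|_{t,*}\le\|q\|_{2r,*}$ for $t\le2r$. Hence

$$\|v(t)\|_t+\|\dot v(t)\|_H+[q(t)]_t\le C\zeta\mathbf 1_{t\ge s/2}.\tag{4}$$

Repeat the construction for each pair $(z_r,r)$ in place of $(z,s)$, and continue indefinitely. The pairs of generation $n$ have total norm at most $4^{-n}\zeta$. Their functions $v$ vanish before time $2^{-n-1}s$.

Let $\ell$ be the sum of all these functions. The inequalities (3) telescope, and the remainder tends to zero in $V$. The bounds follow from (4) and

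$$\sum_{n\ge0:\ 2^{-n-1}s\le t}4^{-n}\le C\min\{1,t/s\}.\qquad\blacksquare$$

**Lemma 5 (repair).** Let $0<\sigma<1$ and $z\in\mathcal C$. Let $F\in C^2([0,1];V^*)$ vanish on $[0,\sigma]$. There is $\ell\in X$, vanishing on $[0,\sigma/2]$, such that

$$q:=\ddot\ell+A\ell+F\in\mathcal C^*,\qquad\ell(t)\succeq\mathbf 1_{t\ge\sigma}z,$$

$$\|\ell\|_X+\|q\|_{L^\infty V^*}\le C_\sigma\big(\|z\|+\|F\|_{C^2V^*}\big).$$

*Proof.* Solve $\ddot w+Aw=F$ with zero initial state. The energy identity reads $E(w;t)=\langle F,w\rangle-\int_0^t\langle\dot F,w\rangle$. Applying it also to $\dot w$ gives $\|w\|_{C^1V}\le C\|F\|_{C^2V^*}$. By (P2), $w$ has a majorant $z'$ with a bound of the same form.

Apply Lemma 4 to $z+z'$, with $\psi=0$ and a dyadic $s\le\sigma/2$. Since $\|q\|_*\le t^{-1}\|q\|_{t,*}$, the pressure is bounded in $V^*$ by $C_s\|z+z'\|$. Delay the resulting function by $\sigma/2$ to obtain $\ell'$, and put $\ell=\ell'-w$. ∎

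We use this lemma as follows. Suppose $u'\in X$ is a subsolution on $[0,\sigma]$, and on the whole interval

$$\ddot u'+Au'=f+p'+F,\qquad p'\in\mathcal C^*,\qquad u'+G+z\succeq0,$$

with $p'$ bounded in $V^*$ on $[\sigma/2,1]$. Then $u'+\ell$ is a subsolution with pressure $p'+q$, and

$$j_{u'+\ell}=\langle p',u'+G\rangle+\langle p',\ell\rangle+\langle q,u'+\ell+G\rangle.\tag{5}$$

We call this *repairing* $u'$. Suppose that $\sigma$ is fixed, that $u'$ and $p'|_{[\sigma/2,1]}$ stay bounded, and that $z,F\to0$ in the norms of Lemma 5. Then the repair changes the function, the pressure and the defect by $o(1)$.

## 4. Subsolutions with small defect

**Proposition 6.** For each $\eta\in(0,1)$ there is a subsolution on $[0,1]$ with $J(u)<\eta$ and $\max B_u<\eta$.

*Proof.* **Step 1: a short initial interval.** Let $\psi=u_0+G$. Consider all finite concatenations of damped flows with force $f$ and no drift, started from $(u_0,u_1)$ at any nonnegative time. By (P4), there is a positive nondecreasing function $m$, with $m(0+)=0$, that bounds two quantities for all of them: the distance of the state at time $t$ from $(u_0,u_1)$, and the dissipation up to $t$.

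On each dyadic interval $[r,2r]$ choose the parameters $s=2r$, $M=\delta=m(2r)^{1/2}$ and $\psi$. Let $u^k$ be the concatenation started at time $2^{-k}$. For $k,l\ge n$, the states of $u^k$ and $u^l$ differ by at most $2e\,m(2^{-n})$ on $[2^{-n},1]$. So $u^k$ converges to some $u\in X$ with initial state $(u_0,u_1)$, and $u$ is a damped flow on each dyadic interval.

Let $D_r$ be its dissipation on $[r,2r]$, and put $S_r=\sum_{r'\le r}D_{r'}\le m(2r)$. Then

$$\theta_r:=\frac{D_r}{m(2r)^{1/2}}\le2\big(S_r^{1/2}-S_{r/2}^{1/2}\big),$$

so $\sum\theta_r<\infty$. Lemma 3(c) gives $z_r\in\mathcal C$ with $\|z_r\|_r\le C\theta_r$ and

$$u(t)-u_0\succeq-\sum_{r\le t}(z_r+\theta_r\psi).$$

Let $\ell_r$ be the lift of $(z_r,r)$ from Lemma 4, and put $U=u+\sum\ell_r$. By dominated convergence, $\kappa(t):=C\sum\theta_r\min\{1,t/r\}$ tends to zero as $t\to0$. For small $t$, therefore,

$$U(t)+G\succeq\Big(1-\kappa(t)-\sum_{r\le t}\theta_r\Big)\psi\succeq0 .$$

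Moreover $[p_U(t)]_t\le m(2t)^{1/2}+\kappa(t)$, and $\|U(t)-u_0\|_t$ is bounded. Hence

$$j_U(t)\le[p_U(t)]_t\big(1+\|U(t)-u_0\|_t\big)\to0 .$$

Call a subsolution on $[0,t_0]$ *good* if $J<\eta$ and $\max B<\eta$ there. We have found a good subsolution on some interval $[0,\sigma]$.

**Step 2: continuation with a small penetration.** Fix $\delta>0$ with $(2+C_\sigma)\delta<\eta$, where $C_\sigma$ comes from Lemma 5. Let $u$ be good on $[0,t_0]$, with $\sigma\le t_0<1$. Let $M$ be large, and set $s_0=t_0$ and $z_0=0$.

Suppose $u$ is defined up to $s_i$, and $z_i\in\mathcal C$ satisfies $u+G+z_i\succeq0$ up to that time. Continue $u$ by the damped flow with parameters $s=1$, $M$, $\delta$ and $\psi_i=u(s_i)+G+z_i$. Stop at the first time $s_{i+1}$ at which one of the following occurs:

1. $\|u(t)-u(s_i)\|=\delta/M$;
2. the total dissipation $B_u(t_0)-B_u(t)$ equals $\delta$;
3. $t=1$.

Let $D_i\le\delta$ be the dissipation on this interval. Add the element supplied by Lemma 3(c) to $z_i$ to obtain $z_{i+1}$. Then $\|z_{i+1}\|\le C\delta/M$, and on $[s_i,s_{i+1}]$,

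$$u+G+z_{i+1}\succeq(1-D_i/\delta)\psi_i\succeq0,$$

$$j_u=\langle p_u,\psi_i\rangle-\langle p_u,z_i\rangle+\langle p_u,u-u(s_i)\rangle\le2\delta .$$

Repeat until event 2 or 3 occurs.

This takes finitely many steps. Suppose otherwise, so that $s_i\uparrow s_*\le1$. Let $w$ be the flow with $\psi=0$ started from the state of $u$ at $s_k$. The $\psi_i$ are bounded, so Lemma 3(d) gives

$$E(u-w;t)\le R\sum_{i\ge k}D_i\qquad(s_k\le t<s_*),$$

with $R$ independent of $k$. For large $k$ it follows that $\|u-w\|\le\delta/(4M)$ there. Then $\|w(s_{i+1})-w(s_i)\|\ge\delta/(2M)$ for all $i\ge k$. This contradicts the continuity of $w$ at $s_*$.

**Step 3: repair and iteration.** Let $t_1$ be the final time in Step 2. Repair $u$ on $[0,t_1]$, using $F=0$ and the final $z_i$. After enlarging $C_\sigma$ by a fixed factor, we have $\|\ell\|_X\le C_\sigma\delta/M$.

On $[t_0,t_1]$ we have $\|p_u\|_*\le M$. By (5), the new defect there is at most $(2+C_\sigma)\delta+O(1/M)$. On $[0,t_0]$ the defect changes by $O(1/M)$. The energy excess changes by $O(1/M)$ everywhere.

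For large $M$ we thus obtain a good subsolution on $[0,t_1]$. Either $t_1=1$, or its final energy excess is at most the old value $B_u(t_0)$ minus $\delta/2$. By (P3), the energy excess of good subsolutions is bounded below in terms of the data. Since $\delta$ is fixed, finitely many repetitions reach $t=1$. ∎

## 5. Smoothing in time

**Lemma 7.** Let $u$ be a subsolution, $0<\sigma<1/3$ and $\eta>0$. There are a subsolution $\bar u$ and continuous, compactly supported functions $P,\Phi\ge0$ on $[2\sigma,1]\times\Gamma$ with the following properties. First,

$$\|\bar u-u\|_X\le\eta,\qquad j_{\bar u}(t)\le\operatorname*{ess\,sup}_{(0,t)}j_u+\eta,\qquad\Pi(\bar u,t)\le\Pi(u,t-\eta)+\eta\quad(t>\eta).$$

Second, for $t\ge2\sigma$,

$$
\begin{gathered}
p_{\bar u}-P\in\mathcal C^*,\qquad\|p_{\bar u}-P\|_*\le\eta,\qquad\gamma(\bar u+G)\ge\Phi,\\
\int_\Gamma P\Phi\le j_{\bar u}\le\int_\Gamma P\Phi+\eta .
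\end{gathered}\tag{6}
$$

*Proof.* Let $\varrho_l\ge0$ be a mollifier supported in $(0,l)$, with $l<\min\{\sigma/2,\eta\}$. On $[\sigma,1]$ let $u_l,p_l,f_l$ be the time convolutions of $u,p_u,f$ with $\varrho_l$. Then $u_l\in C^\infty([\sigma,1];V)$, and

$$\ddot u_l+Au_l=f_l+p_l,\qquad u_l+G\succeq0,\qquad p_l\in\mathcal C^* .$$

The pressure $p_u$ is bounded on $[\sigma/2,1]$, and $u$ is uniformly continuous in $V$. So, uniformly as $l\to0$,

$$\langle p_l,u_l+G\rangle-\varrho_l*j_u=\int\varrho_l(t-s)\langle p_u(s),u_l(t)-u(s)\rangle\,ds\to0 .\tag{7}$$

Choose $\zeta=\zeta(l)>0$, tending to zero, that bounds $\|u-u_l\|_X+\|f-f_l\|_{L^1H}$ on $[\sigma,1]$. The constants in $O(\zeta)$ below do not depend on $l$.

*Matching the state and the force.* Let $v$ be the damped flow on $[\sigma,1]$ with $s=1$, $M=\zeta$, $\psi=0$ and force $f-f_l$. Start it from the state of $u-u_l$. By (P3), $\|v\|_X=O(\zeta)$ and its dissipation is $O(\zeta^2)$. Its pressure $q$ has norm at most $\zeta$. By Lemma 3(c) and (P2), $v\succeq-z_1$ for some $z_1\in\mathcal C$ of norm $O(\zeta)$. Put $u'=u$ on $[0,\sigma]$ and $u'=u_l+v$ afterwards. Then $u'\in X$.

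*Choosing $P$.* By (P1), approximate $p_u$ in $L^1(\sigma/2,1;V^*)$ by simple functions whose values are nonnegative elements of $C_c^\infty(\Gamma)$. Convolve with $\varrho_l$. For fixed $l$, this gives a smooth, compactly supported $P\ge0$ with $\|P-p_l\|_{C^2([\sigma,1];V^*)}\le\zeta$.

*Choosing $\Phi$.* Take $\chi_\Gamma\in C_c(\Gamma;[0,1])$ equal to one on the spatial support of $P$. The elements of $V$ that are smooth near $\operatorname{supp}\chi_\Gamma$ are dense. Interpolating such elements linearly in time, choose $\varphi$ with $\|\varphi-u_l-G\|_{W^{1,1}V}\le\zeta$. Let $z_2$ be a majorant of this difference, and put $\Phi=\chi_\Gamma(\gamma\varphi)_+$. Then $\|z_2\|=O(\zeta)$, and

$$\gamma(u_l+G+z_2)\ge\Phi,\qquad\int_\Gamma P\Phi\ge\langle P,\varphi\rangle=\langle p_l,u_l+G\rangle+O(\zeta).\tag{8}$$

*Repair.* Let $\chi(t)\in[0,1]$ be smooth, zero on $[0,\sigma]$ and one on $[2\sigma,1]$. On $[\sigma,1]$ we have $\ddot u'+Au'=f+p'+F$, where

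$$p'=(1-\chi)p_l+\chi P+q\in\mathcal C^*,\qquad F=\chi\,(p_l-P).$$

Repair $u'$ with $z=z_1+z_2$ to obtain $\bar u$.

Up to errors $O(\zeta)$, the function $\bar u$, its pressure and its defect equal $u$, $p_u$, $j_u$ on $[0,\sigma]$, and equal $u_l$, $p_l$, $\langle p_l,u_l+G\rangle$ on $[\sigma,1]$. For $t\ge2\sigma$ we also have $p_{\bar u}-P\in\mathcal C^*$ and $\bar u\succeq u_l+z_2$. All the assertions now follow from (7) and (8) when $l$ is small. ∎

## 6. Surface waves

### The frozen half-space problem

At a point of $\Gamma$, let $c_S^2=\mu/\rho$ and $c_P^2=(\lambda+2\mu)/\rho$. The material parameters range over a compact set on which $0<c_S<c_P$. For a speed $0<\upsilon<c_S$ put

$$\alpha=\sqrt{1-\upsilon^2/c_P^2},\qquad\beta=\sqrt{1-\upsilon^2/c_S^2},\qquad\mathcal R=4\alpha\beta-(1+\beta^2)^2 .$$

With $x=\upsilon^2/c_S^2$ and $k=c_S^2/c_P^2$,

$$16\alpha^2\beta^2-(1+\beta^2)^4=-x\big[x^3-8x^2+(24-16k)x-16(1-k)\big].$$

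The cubic is strictly concave on $[0,1]$, negative at $0$ and positive at $1$. So $\mathcal R$ has exactly one zero, the Rayleigh speed $c_R$. This zero is simple, so $c_R$ is smooth on $\Gamma$. We have $\mathcal R<0$ for $c_R<\upsilon<c_S$.

Freeze the coefficients at the point. Let $Z>0$ be the depth, let $\xi\ne0$ be tangential, and put $\hat\xi=\xi/|\xi|$ and $c=\upsilon|\xi|$. Fields $W(Z)e^{i(\xi\cdot x-ct)}$ solve the elastic equations when $W$ solves a constant-coefficient system $\mathcal L_0W=0$. Its characteristic exponents are $\pm\alpha|\xi|$ and $\pm\beta|\xi|$. A basis of the decaying solutions, with their tractions $-\mathsf S\nu$ at $Z=0$, is:

| Solution | Traction divided by $\mu\lvert\xi\rvert$ |
|---|---|
| $W_P=(i\hat\xi-\alpha\nu)e^{-\alpha\lvert\xi\rvert Z}$ | $2i\alpha\hat\xi-(1+\beta^2)\nu$ |
| $W_S=(-i\beta\hat\xi+\nu)e^{-\beta\lvert\xi\rvert Z}$ | $-i(1+\beta^2)\hat\xi+2\beta\nu$ |
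| $\mathbf t\,e^{-\beta\lvert\xi\rvert Z}$, with $\mathbf t$ in a basis of $\{\xi,\nu\}^\perp$ | $\beta\mathbf t$ |

The combination

$$W=\frac{(1+\beta^2)W_P+2\alpha W_S}{\alpha(1-\beta^2)}$$

has $W(0)\cdot\nu=1$ and traction $\Lambda\nu$, where

$$\Lambda=\frac{\mu|\xi|\,\mathcal R}{\alpha(1-\beta^2)}.\tag{9}$$

Thus **$\Lambda<0$ above the Rayleigh speed**.

The table also gives two solvability statements for decaying solutions. If $\mathcal R\ne0$, the full traction can be prescribed. In all cases, the tangential traction and the normal displacement can be prescribed. In both problems the solution is unique.

### Waves on the curved surface

A *patch* is an open set $O\Subset\Gamma$ with coordinates $y$ near $\overline O$ such that $\xi=\nabla_\Gamma y_1$ has length $1/c_R$. Every point lies in a patch: take semigeodesic coordinates for $c_R^{-2}$ times the surface metric.

Fix a constant $c\ge1$ with $c\,c_R<c_S$ on $\overline O$. The phase $\vartheta=y_1-ct$ has speed $\upsilon=c\,c_R$. This defines $W(y,Z)$ and $\Lambda(y)$. Let $r$ be the inward distance to $\Gamma$. Let $\chi(r)\in[0,1]$ be a cutoff to a thin collar, equal to one near $r=0$.

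A *profile* is a smooth function of $(t,y,Z)$ that decreases rapidly in $Z\ge0$, together with all its derivatives. The next lemma is a standard boundary-layer expansion; compare [CW].

**Lemma 8.** Let $b\in C_c^\infty((0,\infty)\times O)$ be complex valued. For $\omega\ge1$ there are fields

$$w_\omega[b]=\chi(r)\big[b(t,y)W(y,\omega r)+\omega^{-1}\widetilde W_\omega(t,y,\omega r)\big]e^{i\omega\vartheta},$$

with profile bounds on $\widetilde W_\omega$ uniform in $\omega$, such that

$$\ddot w_\omega+Aw_\omega=\pi_\omega e^{i\omega\vartheta}+F_\omega,\qquad\|F_\omega\|_{C^2V^*}=O(\omega^{-2}).$$

Here $\pi_\omega$ is a smooth function of $(t,y)$ with the following properties.

- If $c>1$, then $\pi_\omega=\omega\Lambda b$ exactly.
- If $c=1$, then $\sup|\pi_\omega|=O(1)$.

All terms depend linearly on $b$, and locally in $(t,y)$.

*Proof.* Insert $\sum_{l=0}^{l_0}\omega^{-l}W_l(t,y,\omega r)e^{i\omega\vartheta}$, with $W_0=bW$, into the equation and the traction. Expand the coefficients in $r=Z/\omega$. At each order $l\ge1$ we obtain an equation $\mathcal L_0W_l=H_l$, where $H_l$ is a profile determined by the earlier terms.

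To solve it, extend $H_l$ to a Schwartz function of $Z\in\mathbb R$ by a fixed linear extension operator. Invert $\mathcal L_0$ by Fourier transform, which is possible because it has no imaginary characteristic exponent. Then add a decaying homogeneous solution to meet the boundary conditions. These operations are smooth in the parameters $(t,y)$.

If $c>1$, we require the whole traction to vanish at each order $l\ge1$. If $c=1$, we require the tangential traction at that order, and $W_l|_{Z=0}\cdot\nu$, to vanish. In this case $\Lambda=0$, so the normal traction is $O(1)$.

For $l_0$ large, the interior and boundary residuals and their first two time derivatives are uniformly $O(\omega^{-2})$. The cutoff adds an error smaller than any power of $\omega^{-1}$. Green's formula gives the assertion. ∎

## 7. Two perturbations

The first perturbation removes the defect at a cost proportional to its square root.

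**Proposition 9.** For every subsolution $u$ and every $\eta>0$ there is a subsolution $\hat u$ with

$$J(\hat u)\le\eta,\qquad\|\hat u-u\|_X\le C\sqrt{J(u)}+\eta,$$

$$\Pi(\hat u,t)\le\Pi(u,t-\eta)+C\sqrt{J(u)}+\eta\qquad(t>\eta).$$

*Proof.* It suffices to obtain these bounds with additive errors that tend to zero with $\eta$. Choose $\sigma<1/3$ such that $j_u\le\eta$ on $(0,3\sigma)$. Take $\bar u,P,\Phi$ from Lemma 7, and extend $P,\Phi$ constantly in time past $t=1$.

**Step 1: cells.** Cover the spatial support of $P$, up to a set of small measure, by finitely many disjoint small patches. On each patch choose $c$ so that $1/10<\beta<1/5$. Then $\mathcal R\le-1/5$, so $c>1$. By (9) and compactness of the material parameters,

$$C^{-1}\le m:=-1/\Lambda\le C,\qquad c+|\xi|\le C,\qquad|W|+|\partial_ZW|\le Ce^{-Z/C}.\tag{10}$$

These constants do not depend on the patch. We use one collar for all patches, thin enough that its metric is comparable, within a factor $2$, to the product metric.

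We claim that there are finitely many smooth functions $b_i$ and constants $L_i>0$ as follows. The $b_i$ have disjoint compact supports, each in $(2\sigma,\infty)\times O$ for some patch $O$, and

$$0\le b_i\le P,\qquad L_i\,m\,b_i\le\Phi,\tag{11}$$

$$I(t):=\sum_iL_i\int_\Gamma m\,b_i^2\ \ge\int_\Gamma P\Phi-\eta\qquad(3\sigma\le t\le1).\tag{12}$$

On each patch, take a fine cubical grid in the space-time coordinates $(\vartheta,y)$. Keep the closed cubes $Q\subset(2\sigma,\infty)\times O$ that meet $\{t\le1\}$ and on which $P,\Phi>0$. For each of them set

$$b=\chi_Q\min_QP,\qquad L=\frac{\min_Q\Phi}{\min_QP\cdot\max_Qm}.$$

Here $0\le\chi_Q\le1$ is supported inside $Q$ and equals one except in a relatively thin margin.

At fixed $t$, the coordinate $\vartheta$ is a translate of $y_1$. The margins therefore have small measure on *every* time slice. Uniform continuity of $P$, $\Phi$ and $m$ gives (12), and (11) is immediate. By (11) and (6),

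$$0\le I(t)\le J(u)+\eta\qquad(0\le t\le1).\tag{13}$$

**Step 2: the perturbation.** Fix a cell and drop its index. For large $k$ let

$$N=\lceil e^{Lk/2}\rceil,\qquad\kappa_n=1-n/N\quad(1\le n\le N).$$

Then

$$\frac2k\sum_n\frac{\kappa_n}n=L+o(1),\qquad\frac2k\sum_n\frac{\kappa_n^2}n=L+o(1).\tag{14}$$

Define

$$w=2\operatorname{Re}\sum_{n=1}^N\frac{\kappa_n}{nk}\,w_{nk}[-mb].$$

By Lemma 8, $\ddot w+Aw=q+F$, where $\|F\|_{C^2V^*}=O(k^{-3})$ and

$$q=2b\sum_n\kappa_n\cos nk\vartheta,\qquad\gamma w=-mb\,\frac2k\sum_n\frac{\kappa_n}n\cos nk\vartheta+O(k^{-2}).\tag{15}$$

The last error is uniform on $\Gamma$. Positivity of the Fejér kernel $1+2\sum\kappa_n\cos nx$, together with (11) and (14), gives

$$q\ge-b\ge-P,\qquad\gamma w\ge-\Phi-o(1).\tag{16}$$

**Step 3: the energy norm.** We have $\|w\|_H=O(\sum_n(nk)^{-3/2})=o(1)$. Up to an $L^2$ error of the same size, the space-time gradient of $w$ is

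$$2\chi(r)\operatorname{Re}\sum_n\kappa_n\,b\,S(y,nkr)\,e^{ink\vartheta}.$$

Here $S$ is a fixed profile, and $|S(y,Z)|\le Ce^{-Z/C}$ by (10).

Integrate the squared modulus of the sum over $\Gamma\times(0,\infty)$ with the product measure. By (14), the diagonal terms contribute at most $CL\int_\Gamma b^2+o(1)$. For $n\ne n'$, two integrations by parts in $y_1$ bound the corresponding term by

$$O\big(k^{-2}(n-n')^{-2}(nk)^{-1}\big).$$

These terms sum to $O(k^{-2})$, because $\log N=O(k)$.

From now on $w,q,F$ denote the sums over all cells. The supports are disjoint, so (16) still holds. By (10) and (13),

$$\|w\|_X^2\le C(J(u)+\eta)+o(1).\tag{17}$$

**Step 4: the pressure norm.** On each patch let $Y=c\,\xi/|\xi|^2$, viewed as a tangential vector field and extended independently of $r$. Then $|Y|\le C$, $Yr=0$ and $(\partial_t+Y)\vartheta=0$. For $v\in V$, integration by parts on each cell gives

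$$(\ddot w,v)=(\dot w,Yv)+\int_\Omega\big[\rho(\partial_t+Y)\dot w+\operatorname{div}(\rho Y)\,\dot w\big]\cdot v .$$

On a cell, the bracket has the form $\operatorname{Re}\sum_nh_ne^{ink\vartheta}$, with

$$\|h_n\|_{L^2}+\|\partial_{y_1}h_n\|_{L^2}=O\big((nk)^{-1/2}\big).$$

One integration by parts in $y_1$ bounds the integral by $O(k^{-3/2})\|v\|$. The supports are disjoint, so the terms $(\dot w,Yv)$ total at most $C\|\dot w\|_H\|v\|$. Since $q=\ddot w+Aw-F$,

$$\|q\|_{L^\infty V^*}\le C\|w\|_X+o(1).\tag{18}$$

**Step 5: the defect.** If $v\in V$ is smooth near the closures of the patches, two integrations by parts give $\langle q,v\rangle=O(k^{-2})$. Such $v$ are dense, $q$ is bounded in $V^*$, and $\bar u$ has compact range in $V$. Hence

$$\langle q,\bar u+G\rangle=o(1).$$

Since $w$ is bounded in $V$ and tends to zero in $H$, its trace tends to zero in $L^2(\Gamma)$. By (6),

$$|\langle p_{\bar u},w\rangle|\le\eta\|w\|_X+o(1).$$

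To compute $\langle q,w\rangle$, work on one cell. There $|q|\le q+2b$ and $\int_\Gamma q=o(1)$, so $q$ is bounded in $L^1(\Gamma)$. The error in (15) therefore contributes $o(1)$.

Now multiply the two cosine sums in (15). By (14), the nonoscillating part is $-mb^2(L+o(1))$. The other terms have frequencies $(n\pm n')k\ne0$. Their integrals sum to $O(k^{-2})$, as in Step 3. Summing over the cells gives

$$\langle q,w\rangle=-I(t)+o(1).$$

Consequently

$$\langle p_{\bar u}+q,\ \bar u+w+G\rangle\le j_{\bar u}-I+\eta\|w\|_X+o(1)\le2\eta+\eta\|w\|_X+o(1).\tag{19}$$

For $t\ge3\sigma$, the last inequality follows from (6) and (12). For $t<3\sigma$, it follows from $j_{\bar u}\le2\eta$.

**Step 6: repair.** By (6) and (16), $p_{\bar u}+q\in\mathcal C^*$. Also $\bar u+w+G+o(1)z_0\succeq0$, where $z_0\in\mathcal C$ is fixed with $\gamma z_0\ge1$ on the patches. Repair $\bar u+w$ to obtain $\hat u$. For large $k$, the required bounds follow from (17)–(19) and Lemma 7. ∎

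The second perturbation uses Rayleigh waves to add energy with almost no increase of the defect.

**Proposition 10.** Let $u$ be a subsolution, let $h\in C_c^\infty(0,\infty)$ be complex valued, and let $\eta>0$. There is a subsolution $u^h$ with

$$J(u^h)\le J(u)+\eta,\qquad\big|B_{u^h}-B_u-|h|^2\big|\le\eta,$$

$$\|u^h-u\|_X\le C\max_{[0,1]}|h|+\eta,\qquad\Pi(u^h,t)\le\Pi(u,t-\eta)+\eta\quad(t>\eta).$$

For two such functions $h,h'$ we can also arrange that $E(u^h-u^{h'};1)\ge|h(1)-h'(1)|^2-\eta$.

*Proof.* Choose $\sigma<1/3$ with $\operatorname{supp}h\subset(2\sigma,\infty)$. Take $\bar u$ from Lemma 7 with a tolerance $\eta'\ll\eta$. Fix one patch $O$, the value $c=1$, and a nonzero real $b_0\in C_c^\infty(O)$. Put

$$w=\omega^{-1/2}\operatorname{Re}w_\omega[h\,b_0].$$

Substitute $Z=\omega r$ in the energy integral. The terms containing $e^{\pm2i\omega\vartheta}$ tend to zero, by integration by parts. The remaining terms tend to $|h(t)|^2$ times a positive constant. Normalise $b_0$ so that

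$$E(w;t)=|h(t)|^2+o(1).\tag{20}$$

Also $\|w\|_H\to0$, and the state of $w$ tends weakly to zero, uniformly in $t$. The states of $\bar u$ form a compact set, and $f\in L^1H$. Hence $B_{\bar u+w}=B_{\bar u}+|h|^2+o(1)$.

Let $\chi_1\in C_c^\infty((2\sigma,\infty)\times O)$ be a fixed function with $\chi_1\ge|\pi_\omega|$ for all $\omega$. Then $\ddot w+Aw=q+F$, where

$$q=\omega^{-1/2}\big(\operatorname{Re}(\pi_\omega e^{i\omega\vartheta})+\chi_1\big)\ge0,\qquad F=\omega^{-1/2}(\operatorname{Re}F_\omega-\chi_1).$$

Both $q$ and $\gamma w$ tend to zero uniformly, and $F\to0$ in $C^2V^*$. As before, $|\langle p_{\bar u},w\rangle|\le\eta'\|w\|_X+o(1)$.

Repairing $\bar u+w$ gives $u^h$, for $\eta'$ small and then $\omega$ large. For the last assertion, use the same $\bar u$ and $\omega$ for both functions, and apply (20) to $h-h'$. ∎

For non-uniqueness we need these constructions to respect a common past.

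**Lemma 11.** Suppose finitely many subsolutions coincide on $[0,t']$, and let $0<t''<t'$. Then their modifications in Proposition 9 can be chosen to coincide on $[0,t'']$. The same holds in Proposition 10 if the functions $h$ also coincide on $[0,t']$.

*Proof.* Use the same $\sigma<t''$, tolerances, mollifier, cutoffs, patches, grids and frequencies for the whole family.

In Lemma 5, the linear solution $w$ depends causally on $F$. Use a single lift $\ell'$ for the whole family, namely the lift of the sum of all the elements $z+z'$. It is still arbitrarily small, because the family is finite.

In Lemma 7, the mollifier and the damped flow use only the past. The simple functions can be chosen to agree before $t'$. The interpolants $\varphi$ can be chosen to agree up to the last node before $t'$ of a fine common mesh.

In Proposition 9, cubes that lie within the common time interval receive the same $b$ and $L$. Finally, the waves of Lemma 8 depend locally on $b$.

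Each operation therefore shortens the common interval by at most a mesh size or the time diameter of a cube. Both can be made arbitrarily small. ∎

## 8. Proof of the main results

*Proof of Theorem 1.* Choose strictly monotone sequences $0<\tau_n\uparrow\tau$ and $1>\tau_n'\downarrow\tau$. Let $\delta_n=\delta_0\theta^n$. The constants $\theta\le1/8$ and $\delta_0<\min\{1,\frac13\min\varepsilon\}$ will be taken small.

We construct a binary tree of subsolutions. Those at level $n$ coincide on $[0,\tau_n']$ and satisfy

$$
\begin{gathered}
J(u)\le\delta_n^4,\qquad\varepsilon-B_u\ge2\delta_n\ \text{ on }[0,1],\\
\varepsilon-B_u\le4\delta_n\ \text{ on }[\tau_n,1]\quad\text{if }n\ge1 .
\end{gathered}\tag{21}
$$

Proposition 6 supplies the root. By (P3), all functions satisfying (21) lie in a bounded subset of $X$ determined by the data and $\max\varepsilon$.

**The children of a node.** Let $u$ be at level $n$. Proposition 9 gives $u'$ with

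$$J(u')\le\delta_{n+1}^4/2,\qquad\|u'-u\|_X\le C\delta_n^2 .$$

If $\delta_0$ is small, (P3) gives $|B_{u'}-B_u|\le\delta_n$. So $\varepsilon-B_{u'}\ge\delta_n$ on $[0,1]$. For $n\ge1$, also $\varepsilon-B_{u'}\le5\delta_n$ on $[\tau_n,1]$.

By mollification, choose a smooth $h_0>0$ with

$$\big|h_0^2-(\varepsilon-B_{u'}-3\delta_{n+1})\big|\le\delta_{n+1}/2\quad\text{on }[0,1].$$

Let $\chi\in C_c^\infty((\tau_n,\infty);[0,1])$ equal one on $[\tau_{n+1},1]$. Let $\phi$ be real and smooth, with $\phi=0$ on $[0,\tau_0']$ and $\phi(1)=\pi$. Apply Proposition 10 to $u'$ with

$$h^+=\chi h_0,\qquad h^-=e^{i\phi}\chi h_0 .$$

For small tolerances, the two resulting subsolutions $u^\pm$ satisfy (21) at level $n+1$. We treat all nodes of level $n$ together, with a common narrow mollifier for $h_0$. By Lemma 11, all their children can be made to coincide on $[0,\tau_{n+1}']$.

We have $|h^\pm(1)|^2\ge\delta_n/2$. For $n\ge1$, we also have $|h^\pm|^2\le5\delta_n$ on $[0,1]$. With small tolerances, therefore,

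$$\|u^+-u^-\|_X\ge\sqrt{\delta_n}\quad(n\ge0),\qquad\|u^\pm-u\|_X\le C\sqrt{\delta_n}\quad(n\ge1),\tag{22}$$

$$\Pi(u^\pm,t)\le\Pi(u,t-2^{-n})+C\delta_n^2\qquad(t>2^{-n}).\tag{23}$$

**Limits along branches.** By (22), each branch $(u^{(n)})$ converges in $X$ to some $u$. The limit has initial state $(u_0,u_1)$ and takes values in $K$.

Fix $t>0$ and choose $n_0$ with $\sum_{n\ge n_0}2^{-n}<t/2$. By (23), for $n\ge n_0$,

$$\Pi(u^{(n)},t)\le\Pi(u^{(n_0)},t/2)+C\sum_l\delta_l^2 .$$

The pressures converge to $p_u$ in distributions, and hence weakly-star in $L^\infty(t,1;V^*)$. So $p_u\in\mathcal C^*$. Since $u^{(n)}\to u$ strongly in $C([0,1];V)$,

$$\int_t^1\langle p_u,u+G\rangle=\lim_n\int_t^1j_{u^{(n)}}=0 .$$

The integrand is nonnegative, so it vanishes almost everywhere. Thus $u$ is a solution. By (21), $B_u\le\varepsilon$ on $[0,1]$, with equality on $[\tau,1]$.

All these limits coincide on $[0,\tau]$. The constant in (22) does not depend on $\theta$, so we can choose $\theta$ with

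$$C\sum_{l>n}\sqrt{\delta_l}<\tfrac12\sqrt{\delta_n}.$$

Then distinct branches have distinct limits, and there are uncountably many branches. ∎

*Proof of Corollary 2.* Given $(u_0,u_1)\in K\times H$, apply Theorem 1 on $[0,T+\tau]$ with $\varepsilon\equiv\tau$. The solutions share their state at time $\tau$. They are pairwise distinct on $[\tau,T+\tau]$, and have constant energy there. After a time translation, this common state has the required property. By (P4), it tends to $(u_0,u_1)$ as $\tau\to0$. ∎
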